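# Round-Optimal Sublinear Methods for Matrix Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many rounds of access to the payoff matrix are needed to approximately solve a zero-sum game. For $A\in[-1,1]^{m\times n}$, we give a Las Vegas algorithm that finds an $\epsilon$-equilibrium after querying $A$ in $O(\epsilon^{-1/2}\log(m+n))$ batches. Its running time is $O((m+n)\epsilon^{-2}\log(m+n))$, the same as that of the Grigoriadis–Khachiyan method. It is also a streaming algorithm with $\widetilde O(\epsilon^{-1/2})$ passes and $O((m+n)\epsilon^{-3/2})$ words of memory. The best previous bounds were $\widetilde O(\epsilon^{-1})$ rounds in sublinear time and $\widetilde O(\epsilon^{-2/3})$ passes. The latter is optimal for methods that compute one matrix-vector product per pass.

We prove that the exponent $1/2$ is optimal for all algorithms. On $n\times n$ games, estimating the value takes $\Omega(\epsilon^{-1/2})$ rounds or passes, even with $\widetilde\Omega(n^2\epsilon^{7/2})$ queries or bits of memory. We also show that for tall games the optimal exponent becomes $2/3$ when the memory is polynomially smaller than the number of rows.

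## 1 Introduction

We study the matrix game

$$\min_{x\in\Delta^n}\max_{y\in\Delta^m} y^\top Ax,\qquad A\in[-1,1]^{m\times n}, \tag{1}$$

which captures two-player zero-sum games, linear programs with bounded solutions, and margin maximization.

Fast methods for (1) read $A$ selectively. Grigoriadis and Khachiyan [GK95] sample one row and one column per iteration, and run in sublinear time. Carmon, Jin, Sidford and Tian [CJST19, CJST20] combine sampling with variance reduction and bring the iteration cost down to nearly constant. These methods are highly adaptive: the distribution of each sample depends on the answer to the previous one. When the matrix is streamed, distributed or stored externally, each such dependence costs a pass or a round trip.

Exact gradient methods are less adaptive, but read the whole matrix in every iteration. Their $\widetilde O(\epsilon^{-1})$ iteration count [Nem04, Nes05] stood for two decades. Karmarkar, O'Carroll and Sidford [KOS25, KOS26] lowered it to $\widetilde O(\epsilon^{-2/3})$, which is optimal for matrix-vector products [KS25, WF26]. A pass over the data can do much more than one product, so that lower bound leaves a basic question open:

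*How many times must an algorithm return to the matrix if it cannot afford to read or store all of it?*

We show that the answer is $\widetilde\Theta(\epsilon^{-1/2})$, and that a sublinear-time method attains it.

### 1.1 Our results

Table 1 compares our bounds with earlier ones.

| Method | Rounds or passes | Entries read in total |
|---|---|---|
| Row-column sampling [GK95] | $\epsilon^{-2}$ | $(m+n)\epsilon^{-2}$ |
| Variance reduction [CJST19] | $\sqrt{\mathsf{nnz}/(m+n)}\,\epsilon^{-1}$ | $\mathsf{nnz}+\sqrt{\mathsf{nnz}(m+n)}\,\epsilon^{-1}$ |
| Exact gradient [Nem04, Nes05] | $\epsilon^{-1}$ | $\mathsf{nnz}\cdot\epsilon^{-1}$ |
| Minibatch mirror prox [JKN13] | $\epsilon^{-1}$ | $(m+n)\epsilon^{-2}$ |
| Matvec-optimal method [KOS26] | $\epsilon^{-2/3}$ | $\mathsf{nnz}\cdot\epsilon^{-2/3}$ |
| **Theorem 1** | $\epsilon^{-1/2}$ | $(m+n)\epsilon^{-2}$ |

**Table 1.** Adaptivity of methods for (1), omitting logarithmic factors. Here $\mathsf{nnz}$ is the number of nonzeros of $A$. Every method listed uses $(m+n)\,\mathrm{poly}(1/\epsilon)$ memory.

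**A sublinear method with few rounds.** Theorem 1 gives an algorithm whose time and query bounds equal those of [GK95] up to a constant factor. It uses $O(\epsilon^{-1/2}\log(m+n))$ rounds instead of $O(\epsilon^{-2}\log(m+n))$. Each round reads many rows and columns, so there is no conflict with the matrix-vector lower bounds.

**Optimality.** Theorem 2 shows that $\Omega(\epsilon^{-1/2})$ rounds or passes are necessary for every randomized algorithm. This holds even if the algorithm may read or remember a $\mathrm{poly}(\epsilon/\log n)$ fraction of the matrix. For any budget between $n^{1+\sigma}$ and $n^{2-\sigma}$, and $n^{-\sigma/4}\le\epsilon\le\log^{-2}n$, the two bounds agree up to a constant depending on $\sigma$ (Corollary 1).

**Sublinear memory.** The improvement needs memory roughly proportional to the number of strategies. Theorem 3 shows that tall games take $\widetilde\Theta(\epsilon^{-2/3})$ passes when the memory is $m^{1-\sigma}$.

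**Applications.** Linear programs whose primal and dual solutions have $\ell_1$ norms $R$ and $R'$ can be solved in $\widetilde O(\sqrt{RR'/\epsilon})$ rounds. We also obtain a pass lower bound for linear programming that is polynomial in the dimension.

These results concern access to the data. Our algorithm works sequentially between rounds, so we claim no improvement in parallel depth. The exact exponent for memory $\widetilde O(m+n)$ remains open.

### 1.2 Our approach

**Old mass and new mass.** We reduce to a symmetric game $G$, in which one query reveals both a row and the matching column. Like [GK95], we drive a softmax potential from $\ln N$ down to zero, where $N$ is the number of strategies. Let $p$ be the current softmax distribution.

One batch of samples from $p$ lets us simulate, by importance weighting, any strategy $z\le Kp$ for a constant $K$. Call the excess $(z-Kp)_+$ *new mass*. The batch also shows how old mass fares against new mass, since we read whole rows. Only the payoff of new mass against new mass is unknown.

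Consider a proximal step of length $\eta$ that carries new mass $\nu$. The unknown payoffs change the log-weights by at most $\eta\nu$, which is harmless while $\eta\nu=O(1)$. There are two outcomes. If the step is completed, the potential drops by about $\epsilon\eta$. If it is blocked, then $\nu\approx1/\eta$, and the potential drops by about $1/\eta$, because relative entropy is *linear* in the mass that exceeds $Kp$. Balancing gives $\eta=\epsilon^{-1/2}$ and progress $\sqrt\epsilon$ per batch.

For comparison, suppose a blocked step only certified an $\ell_1$ movement of $1/\eta$. Pinsker's inequality would then credit $1/\eta^2$, and balancing would give the exponent $2/3$.

**Simulating the step.** We split the exponential into a part $\phi$ with bounded slope and a tail $\psi$. The first part is estimated from the batch. The tail is evaluated on every coordinate, with the unknown payoffs replaced by a safety margin. Indices drawn from the tail are played at once and queried only at the end of the step. The resulting model is still skew-symmetric, so a single supermartingale controls the whole simulation.

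**The lower bound.** The chain of constraints $x_0\le x_1\le\dots\le x_T$ on the simplex is sensitive to errors of order $T^{-2}$. We replace each of its rows and columns by a hidden set of $\widetilde O(T)$ rows or columns, and each nonzero entry by a biclique. A layer holds about $n^2/\mathrm{poly}(T\log n)$ decoy bicliques that barely interfere with one another. Finding the value then amounts to chasing $T$ pointers through tables of that size.

### 1.3 Related work

**Reusing samples from a reference point.** Deferred sampling [AG15], parallel boosting [KL24], reweighted gradient queries [CJJ+23] and the rejection sampler of [CJJS24] all run several iterations from one reference distribution. They rely on the importance weights staying bounded. We let the weights of some coordinates grow without bound and charge those coordinates to the potential.

Our inner loop is pulled toward its reference point, as in [CJST19, CJST20]. Its Lyapunov function is a variant of the one used for smooth fictitious play [HH05]. Growing a set of explicitly known rows and columns is the idea of the double oracle method [MGB03].

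**Streaming linear programming.** Sublinear methods give small-space streaming algorithms with $\widetilde O(\epsilon^{-2})$ passes [CHW12]. Clarkson's reweighting [Cla95] solves $d$-dimensional programs in a number of passes linear in $d$ [AKZ19], and also underlies the matching algorithm of [Ass24]. We use it in Section 6. Interior point methods take $\widetilde O(\sqrt d)$ passes with $\widetilde O(d^2)$ memory [LSZ+23], which for a square game suffices to store the input.

**Lower bounds.** The bounds of [KS25, WF26] count matrix-vector products, and [KS25] also uses a bidiagonal chain. Pointer chasing [NW93, Yeh20] is a standard source of streaming lower bounds [GO16]. The polynomial pass bound for minimum cut in [ACK19] uses exponentially large weights. Our instances have bounded entries and inverse-polynomial gaps.

### 1.4 Paper organization

Section 2 defines the access models. Section 3 develops the algorithm for symmetric games, and Section 4 applies it to (1). Section 5 proves the matching lower bound. Section 6 treats sublinear memory, and Section 7 gives applications.

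## 2 Preliminaries

### 2.1 The problem and optimality criterion

Write $\mathrm{val}(A)$ for the value of (1), and let

$$\mathrm{Gap}(x,y)=\max_i[Ax]_i-\min_j[A^\top y]_j .$$

An *$\epsilon$-equilibrium* is a pair with $\mathrm{Gap}(x,y)\le\epsilon$.

Our lower bounds apply to an easier task. An algorithm *weakly solves* the game if, with probability at least $2/3$, it outputs either a number within $\epsilon$ of $\mathrm{val}(A)$, or a point $x\in\Delta^n$ with $\max_i[Ax]_i\le\mathrm{val}(A)+\epsilon$.

The notation $\widetilde O$ hides factors polylogarithmic in $m$, $n$ and $1/\epsilon$. We write $\mathsf{rcs}$ for the largest number of nonzeros in a row or column of $A$.

### 2.2 Matrix access models

**A1. Rounds.** In each round the algorithm names a set of entries and then receives all of them. We count the rounds and the total number of entries.

**A2. Passes.** The entries arrive in a fixed adversarial order, and the algorithm may scan them repeatedly. We count the passes and the memory kept between consecutive items. The output is a function of the final memory state. In a *row stream*, each item is a whole row.

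One pass implements one round. Upper bounds count real arithmetic operations, exponentials and random draws at unit cost. Lower bounds count bits and allow unlimited computation.

### 2.3 Pointer chasing

Let $P$ be even. Alice holds $f_{\mathsf A}:[P]\to[P]$ and Bob holds $f_{\mathsf B}:[P]\to[P]$, both independent and uniformly random. Put $f_t=f_{\mathsf A}$ for odd $t$ and $f_t=f_{\mathsf B}$ for even $t$. Define $p_0=1$ and $p_t=f_t(p_{t-1})$.

**Fact 1** ([Yeh20], improving [NW93]). There is a constant $c_0>0$ with the following property. Every deterministic protocol that sends at most $T/2$ messages and outputs the parity of $p_T$ with probability at least $2/3$ uses at least $c_0P/T-T\log_2P$ bits.

The cited theorem allows nearly $T$ messages; this weaker form is all we need.

## 3 Framework

In this section $G\in[-1,1]^{N\times N}$ satisfies $G^\top=-G$, with $N\ge2$, and $\epsilon\in(0,1]$. To *query index $i$* is to read row $i$, which also determines column $i$. We seek a nonzero $u\ge0$ with $Gu\le\epsilon\|u\|_1\mathbf 1$.

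Fix a parameter $\theta\in[1,\epsilon^{-1/2}]$; the main case is $\theta=1$. Set

$$K=e^{2\theta},\qquad \eta=\frac{\theta}{\sqrt\epsilon},\qquad \kappa=\theta\sqrt\epsilon,\qquad \delta=\frac{\kappa}{300K^3\eta^2},\qquad s=\lceil1/\delta\rceil .$$

We will use that $K>7$, that $1\le\theta\le\eta$, and that $\epsilon\eta=\theta^2/\eta=\kappa\le1$.

### 3.1 Splitting the exponential

Define

$$\phi(\alpha)=\begin{cases}e^\alpha&\alpha\le2\theta,\\ K(1+\alpha-2\theta)&\alpha>2\theta,\end{cases}\qquad\qquad \psi(\beta)=K(e^v-1-v),\quad v=(\beta-\theta)_+ .$$

Both functions are nonnegative, nondecreasing, convex and continuously differentiable. Each is twice differentiable except at one point.

**Lemma 1.** The following hold.

1. If $\alpha\le\beta+\theta$, then $e^\alpha\le\phi(\alpha)+\psi(\beta)$.
2. We have $\phi'\le K$, $\phi''\le K$ and $\psi'\le2\psi+K$. If $\beta'\le\beta+\frac12$, then $\psi''(\beta')\le e^{1/2}(\psi'(\beta)+K)$.
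3. We have $(\alpha+\frac\kappa2)\phi'(\alpha)\ge\phi(\alpha)-1+\frac\kappa3$ and $(\beta-\theta)\psi'(\beta)\ge\psi(\beta)$.

*Proof.* Part 1 follows from the identity $e^\alpha=\phi(\alpha)+\psi(\alpha-\theta)$ and the monotonicity of $\psi$.

In part 2, the bounds on $\phi$ are immediate. We have $\psi'(\beta)=K(e^v-1)$, so $\psi'\le2\psi+K$ is equivalent to $2v\le e^v$. Also $\psi''(\beta')\le Ke^{(\beta'-\theta)_+}\le e^{1/2}Ke^v$.

For part 3, convexity gives

$$\phi(-\kappa/2)\ge\phi(\alpha)-(\alpha+\kappa/2)\phi'(\alpha),\qquad \psi(\theta)\ge\psi(\beta)-(\beta-\theta)\psi'(\beta).$$

Now use $\phi(-\kappa/2)=e^{-\kappa/2}\le1-\kappa/3$ and $\psi(\theta)=0$. ∎

### 3.2 The inner loop

Algorithm 1 builds an increment $\zeta=a+b$. The vector $a$ is supported on indices queried in advance. The vector $b$ is supported on indices whose queries are deferred.

> **Algorithm 1: $\mathtt{InnerLoop}(p)$**, for $p\in\Delta^N$.
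>
> 1. Draw $i_1,\dots,i_s$ independently from $p$ and query them. *(First round.)*
> 2. Set $a=b=0\in\mathbb R^N$.
> 3. For $t=1,\dots,s$:
>    - Let $w=\phi'([G(a+b)]_{i_t})$.
>    - Let $\mu=\sum_jp_j\psi'([Ga]_j)$. Draw $j_t=j$ with probability $p_j\psi'([Ga]_j)/\mu$, or arbitrarily if $\mu=0$.
>    - Set $a\leftarrow(1-\delta)a+\delta\eta w\,e_{i_t}$ and $b\leftarrow(1-\delta)b+\delta\eta\mu\,e_{j_t}$.
>    - Exit the loop if $\|a\|_1\ge\eta$, or $\|b\|_1\ge\theta/2$, or $\sum_jp_j\psi([Ga]_j)\ge3$.
> 4. Query the support of $b$. *(Second round.)* Return $\zeta=a+b$ and $G\zeta$.

Step 3 makes no queries. The number $[G(a+b)]_{i_t}$ is an inner product with row $i_t$, and the vector $Ga$ is updated using column $i_t$. Each iteration takes $O(N)$ time. The index $i_t$ is not used before iteration $t$, so it is independent of the state at the start of that iteration.

For the analysis, write $\alpha=G(a+b)$ and $\beta=Ga$, and define

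$$\Lambda=\sum_ip_i\big(\phi(\alpha_i)+\psi(\beta_i)\big)-1+\frac\theta\eta\|b\|_1-\frac\epsilon2\|a\|_1 .$$

Let $\Lambda_t$ be its value after $t$ iterations, so that $\Lambda_0=0$. Let $\mathbb E_t$ denote expectation conditional on $i_1,j_1,\dots,i_{t-1},j_{t-1}$.

**Lemma 2.** If iteration $t$ is executed, it changes $(a,b)$ by at most $1/2$ in $\ell_1$ norm, and

$$\mathbb E_t\Big[\Lambda_t+\frac\kappa6\Big]\le(1-\delta)\Big(\Lambda_{t-1}+\frac\kappa6\Big).$$

*Proof.* Let $a,b,\alpha,\beta$ denote the values before the iteration, and let $\Delta a,\Delta b$ be the changes. No exit condition holds before the iteration. Lemma 1(2) therefore gives $w\le K$ and $\mu\le6+K\le2K$. Hence

$$\|\Delta a\|_1+\|\Delta b\|_1\le\delta\eta(2+3K)\le h:=4K\delta\eta\le\tfrac12 .$$

In particular, every coordinate of $\alpha$ and $\beta$ changes by at most $h$.

*Second-order terms.* By Lemma 1(2), the Taylor remainder of the sum in $\Lambda$ is at most

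$$\frac{h^2}2\Big(K+e^{1/2}(\mu+K)\Big)\le3Kh^2=48K^3\delta^2\eta^2\le\frac{\delta\kappa}6 .$$

*First-order terms.* Put $\bar a_i=p_i\phi'(\alpha_i)$ and $\bar b_i=p_i\psi'(\beta_i)$. Then

$$\mathbb E_t\Delta a=\delta(\eta\bar a-a),\qquad \mathbb E_t\Delta b=\delta(\eta\bar b-b).$$

The expected first-order change of the sum in $\Lambda$ is

$$\bar a^\top G\,\mathbb E_t(\Delta a+\Delta b)+\bar b^\top G\,\mathbb E_t\Delta a=\delta\eta\big(\bar a^\top G\bar a+\bar a^\top G\bar b+\bar b^\top G\bar a\big)-\delta\big(\bar a^\top\alpha+\bar b^\top\beta\big).$$

The first bracket on the right vanishes by skew-symmetry. The vectors $a$ and $b$ stay nonnegative, so their $\ell_1$ norms are linear functions. Adding the changes of these norms gives

$$\mathbb E_t\Lambda_t-\Lambda_{t-1}\le\frac{\delta\kappa}6-\delta\left[\sum_i\bar a_i\Big(\alpha_i+\frac\kappa2\Big)+\sum_i\bar b_i(\beta_i-\theta)+\frac\theta\eta\|b\|_1-\frac\epsilon2\|a\|_1\right].$$

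By Lemma 1(3), the square bracket is at least $\Lambda_{t-1}+\kappa/3$. Rearranging proves the claim. ∎

**Proposition 1.** For the output $\zeta\ge0$ of Algorithm 1, define

$$\Xi=\sum_ip_ie^{[G\zeta]_i}-1-\epsilon\|\zeta\|_1,\qquad\Gamma=\max\{-\Xi,0\}.$$

Then $\Gamma\le3$ always, and $\mathbb E\,\Gamma\ge\kappa/48$.

*Proof.* Let $\tau\le s$ be the number of iterations executed. By the movement bound in Lemma 2, the final vectors satisfy $\|b\|_1\le\theta$ and $\|\zeta\|_1\le2\eta$. Thus $\Gamma\le1+2\kappa\le3$.

Moreover $\alpha_i\le\beta_i+\|b\|_1\le\beta_i+\theta$ for every $i$. Lemma 1(1) then gives

$$\Lambda_\tau\ge\Xi+\frac\theta\eta\|b\|_1+\frac\epsilon2\|a\|_1 . \tag{2}$$

Let $W=(1-\delta)^{-\tau}\in[1,4]$. By Lemma 2, the process $(1-\delta)^{-t}(\Lambda_t+\kappa/6)$ is a supermartingale up to time $\tau$. Optional stopping yields

$$\mathbb E\Big[W\Lambda_\tau+(W-1)\frac\kappa6\Big]\le0 . \tag{3}$$

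We claim that the quantity in brackets is always at least $W(\kappa/12-\Gamma)$. There are three cases.

- If $\|a\|_1\ge\eta$ or $\|b\|_1\ge\theta/2$, then (2) gives $\Lambda_\tau\ge\kappa/2-\Gamma$.
- If $\sum_jp_j\psi(\beta_j)\ge3$, then the definition of $\Lambda$ gives $\Lambda_\tau\ge3-1-\kappa\ge\kappa$.
- Otherwise $\tau=s$. Then $W\ge2$, so $W-1\ge W/2$, while (2) gives $\Lambda_\tau\ge-\Gamma$.

The claim and (3) imply $4\,\mathbb E\,\Gamma\ge\mathbb E[W\Gamma]\ge\kappa/12$. ∎

### 3.3 The outer loop

Define the potential

$$\Psi(u)=\ln\sum_ie^{[Gu]_i}-\epsilon\|u\|_1 .$$

> **Algorithm 2: $\mathtt{OuterLoop}$.**
>
> 1. Set $u=0$. Maintain the vector $Gu$ throughout.
> 2. While $\Psi(u)\ge0$:
>    - Let $p\in\Delta^N$ satisfy $p_i\propto e^{[Gu]_i}$, and compute $\zeta=\mathtt{InnerLoop}(p)$.
>    - If $\Psi(u+\zeta)<\Psi(u)$, set $u\leftarrow u+\zeta$.
> 3. Return $z=u/\|u\|_1$.

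**Proposition 2.** Algorithm 2 returns $z\in\Delta^N$ with $Gz\le\epsilon\mathbf 1$. In expectation it uses $O(\theta^{-1}\epsilon^{-1/2}\log N)$ rounds and queries $O(e^{6\theta}\epsilon^{-2}\log N)$ indices. It spends $O(N)$ time per index.

*Proof.* At termination $\Psi(u)<0$. Hence $u\ne0$ and $\max_i[Gu]_i<\epsilon\|u\|_1$.

Since $\ln x\le x-1$,

$$\Psi(u+\zeta)-\Psi(u)=\ln\sum_ip_ie^{[G\zeta]_i}-\epsilon\|\zeta\|_1\le\Xi .$$

So each iteration decreases $\Psi$ by at least its value of $\Gamma$. The potential starts at $\ln N$ and is nonnegative before the last iteration. The values of $\Gamma$ therefore sum to at most $\ln N+3$.

Each of these values has conditional expectation at least $\kappa/48$, by Proposition 1. Thus the expected number of iterations is at most $48(\ln N+3)/\kappa$. An iteration uses two rounds and at most $2s=O(K^3\eta^2/\kappa)$ indices. Finally, $\eta/\kappa=1/\epsilon$. ∎

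## 4 Matrix games

### 4.1 Symmetrization

We use the reduction of Gale, Kuhn and Tucker [GKT50]. Let $B=(A+3\cdot\mathbf 1\mathbf 1^\top)/4$, whose entries lie in $[1/2,1]$, and let

$$G=\begin{pmatrix}0&B&-\mathbf 1\\-B^\top&0&\mathbf 1\\ \mathbf 1^\top&-\mathbf 1^\top&0\end{pmatrix}.$$

Querying an index of $G$ requires at most one row or one column of $A$.

**Lemma 3.** Let $\epsilon\le1/30$, and suppose $z=(y,x,t)\in\Delta^{m+n+1}$ satisfies $Gz\le\epsilon\mathbf 1$. Then $(x/\|x\|_1,\,y/\|y\|_1)$ is a $120\epsilon$-equilibrium of $A$.

*Proof.* Put $X=\|x\|_1$ and $Y=\|y\|_1$. The hypothesis says

$$Bx\le(t+\epsilon)\mathbf 1,\qquad B^\top y\ge(t-\epsilon)\mathbf 1,\qquad Y\le X+\epsilon .$$

The first two inequalities give $X\le2(t+\epsilon)$ and $Y\ge t-\epsilon$. Hence $1=X+Y+t\le5t+5\epsilon$. It follows that $Y\ge t-\epsilon\ge1/5-2\epsilon>0$ and $X\ge1/10$.

The gap of the normalized pair in the game $B$ is at most

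$$\frac{t+\epsilon}X-\frac{t-\epsilon}Y=\frac{2\epsilon}X+\frac{t-\epsilon}Y\cdot\frac{Y-X}X\le\frac{3\epsilon}X\le30\epsilon .$$

The gap in $A$ is four times the gap in $B$. ∎

### 4.2 Algorithm guarantee

**Theorem 1.** Let $A\in[-1,1]^{m\times n}$, $\epsilon\in(0,1]$ and $\theta\in[1,\epsilon^{-1/2}]$. There is a randomized algorithm that always outputs an $\epsilon$-equilibrium of $A$. In expectation it uses

$$O\!\left(\frac{\log(m+n)}{\theta\sqrt\epsilon}\right)\text{ rounds}\qquad\text{and}\qquad O\!\left(\frac{e^{6\theta}(m+n)\log(m+n)}{\epsilon^2}\right)\text{ time and entry queries.}$$

As a streaming algorithm it makes one pass per round and stores $O(m+n+\theta e^{6\theta}\,\mathsf{rcs}\cdot\epsilon^{-3/2})$ words.

In particular, $\theta=1$ gives $O(\epsilon^{-1/2}\log(m+n))$ rounds in time $O((m+n)\epsilon^{-2}\log(m+n))$.

*Proof.* Apply Proposition 2 to $G$ with accuracy $\epsilon/120$, and then apply Lemma 3. In the streaming model, we keep $O(1)$ dense vectors, together with the nonzeros of the $O(s)$ rows and columns of $A$ queried by the current call to $\mathtt{InnerLoop}$. ∎

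**Remark 1.** The sampled indices and the queried entries determine the entire state of the algorithm. So if the entries of $A$ have $O(\log(m+n))$ bits, then $O(\log(m+n))$ bits per entry query suffice in the bit model of Section 2.2. Markov's inequality turns the expected bounds into worst-case bounds with success probability $2/3$.

## 5 Lower bound

### 5.1 From protocols to games

**Lemma 4.** Suppose Alice and Bob use public randomness to build a matrix $A$, each row of which is determined by the input of one designated player. Suppose that for some fixed $v$, with probability at least $0.95$,

$$p_T\text{ even}\ \Rightarrow\ \mathrm{val}(A)<v-\epsilon,\qquad\qquad p_T\text{ odd}\ \Rightarrow\ \mathrm{val}(A)>v+\epsilon .$$

Suppose also that $P\ge C_0T^2\log P$ for a large enough constant $C_0$. Consider an algorithm that weakly solves the game in at most $T/4-1$ passes or rounds.

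1. In model A2, even on row streams, it needs $\Omega(P/T^2)$ bits of memory.
2. In model A1, if the entries come from a fixed set of constant size, it needs $\Omega(P/T)$ queries.

*Proof.* The players simulate three independent copies of the algorithm in parallel.

In model A2, the stream lists Alice's rows and then Bob's. A pass costs two messages, each containing the three memory states. In model A1, a round costs two messages, in which the players announce the queried entries they hold.

Both players then know the outputs. An estimate of the value is compared with $v$. For an output strategy $x$, each player announces whether one of their rows has $[Ax]_i>v$.

The majority of the three verdicts equals the parity of $p_T$, except with probability at most $7/27+0.05<1/3$. The protocol has at most $T/2$ messages. Fix its randomness by averaging, and apply Fact 1. ∎

### 5.2 Random set systems

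Consider a ground set made of $k$ groups, each of size $q$. A *random transversal* picks one uniform element from each group, independently.

**Lemma 5.** Let $U_1,\dots,U_P$ and $V_1,\dots,V_P$ be independent random transversals. Let $g:[P]\to[P]$ take each value at most $D$ times. Suppose $Dk\le q$ and $Pk\le q^2$. For a fixed index $p^\star$ and a fixed element $\omega$, the sum

$$Z=\sum_{p\ne p^\star}\mathbb 1[\omega\in V_{g(p)}]\cdot|U_p\cap U_{p^\star}|$$

satisfies $\Pr[Z\ge D]\le e^22^{-D}$.

*Proof.* Condition on $U_{p^\star}$ and on all the sets $V_p$. The intersection sizes are then independent $\mathrm{Bin}(k,1/q)$ variables. Each has $\mathbb E\,2^{|U_p\cap U_{p^\star}|}\le e^{k/q}$.

Let $d_{p'}=|g^{-1}(p')|$, so that $kd_{p'}/q\le1$. Using $e^z\le1+2z$ on $[0,1]$,

$$\mathbb E\,2^Z\le\prod_{p'}\mathbb E\exp\Big(\frac{kd_{p'}}q\,\mathbb 1[\omega\in V_{p'}]\Big)\le\prod_{p'}\Big(1+\frac{2kd_{p'}}{q^2}\Big)\le e^{2Pk/q^2}\le e^2 .$$

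Markov's inequality completes the proof. ∎

### 5.3 The hard game

**Theorem 2.** There are constants $c,\epsilon_0>0$ and $n_0$ such that the following holds for $n\ge n_0$ and $n^{-1/2}\le\epsilon\le\epsilon_0$. Consider an algorithm that weakly solves all games in $[-1,1]^{n\times n}$ using at most $c\,\epsilon^{-1/2}$ rounds or passes.

1. In model A1 it makes at least $c\,n^2\epsilon^3/\log^3n$ queries.
2. In model A2, even on row streams, it uses at least $c\,n^2\epsilon^{7/2}/\log^3n$ bits of memory.

*Proof.* Set

$$T+1=\lfloor(9\epsilon)^{-1/2}\rfloor,\quad\gamma=\frac1{T+1},\quad D=\lceil4\log_2n\rceil,\quad k=4D(T+1),\quad q=\Big\lfloor\frac{n-1}{(T+1)k}\Big\rfloor .$$

Let $P$ be the largest even integer not exceeding $q^2/k$. Then $P=\Theta(n^2/(T^5D^3))$. Since $T\le n^{1/4}$, for large $n$ we have $Dk\le q$ and $P\ge C_0T^2\log P$.

*Construction.* Form column layers $0,\dots,T$ and row layers $1,\dots,T+1$. Each layer consists of $k$ groups of size $q$. Reserve one further row, the *anchor*.

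For every $p\in[P]$, publicly draw independent random transversals $S_{t,p}$ in each column layer $t$ and $R_{t,p}$ in each row layer $t$. Define $A$ as follows.

- The anchor has entry $\gamma-\mathbb 1[j\in S_{0,1}]$ in column $j$.
- Row layer $t\le T$ has entries $+1$ on $\bigcup_pR_{t,p}\times S_{t-1,p}$, and entries $-1$ on $\bigcup_pR_{t,p}\times S_{t,f_t(p)}$.
- Row layer $T+1$ has entries $+1$ on $\bigcup_{p\text{ odd}}R_{T+1,p}\times S_{T,p}$.
- All other entries are zero.

Row layer $t\le T$ depends only on $f_t$ and the public sets. The remaining rows are public.

*Interference bounds.* A uniformly random function takes a given value at least $D$ times with probability at most $1/D!$. So with probability $1-o(1)$, both $f_{\mathsf A}$ and $f_{\mathsf B}$ take each value at most $D$ times. Condition on such functions.

Apply Lemma 5 with $p^\star=p_{t-1}$, once with $g$ the identity and once with $g=f_t$. Take a union bound over all rows and columns. With probability $1-o(1)$, both of the following hold.

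- **(I1)** For each row $i$ in a layer $t$, at most $D$ columns $j\in S_{t-1,p_{t-1}}$ satisfy $(i,j)\in R_{t,p}\times S_{t-1,p}$ for some $p\ne p_{t-1}$.
- **(I2)** For each column $j$ in a layer $t\ge1$, at most $D$ rows $i\in R_{t,p_{t-1}}$ satisfy $(i,j)\in R_{t,p}\times S_{t,f_t(p)}$ for some $p\ne p_{t-1}$.

Note that $D/k=\gamma/4$.

*The case of even $p_T$.* Let $x$ be uniform on $\bigcup_{t=0}^TS_{t,p_t}$, so that each of these sets has mass $\gamma$. The anchor has payoff $\gamma-\gamma=0$.

A row in $R_{t,p_{t-1}}$ with $t\le T$ receives $+\gamma$ from column layer $t-1$ and $-\gamma$ from column layer $t$. Its payoff is zero.

Every other row receives a positive contribution of at most $\gamma D/k$, by (I1). For layer $T+1$ this uses that the biclique of $p_T$ is absent. Therefore $\mathrm{val}(A)\le\gamma^2/4$.

*The case of odd $p_T$.* Let $y$ put mass $1/(T+2)$ on the anchor. Let it spread the same mass uniformly over each set $R_{t,p_{t-1}}$, for $1\le t\le T+1$.

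Consider $(T+2)[A^\top y]_j$, and separate the constant $\gamma$ in the anchor from the other contributions. If $j\in S_{t,p_t}$, then row layer $t+1$ contributes $+1$. Row layer $t$, or the anchor when $t=0$, contributes $-1$.

For any other column, the negative contribution is at most $D/k$, by (I2). Therefore

$$\mathrm{val}(A)\ge\frac{\gamma-\gamma/4}{T+2}\ge\frac{\gamma^2}2 .$$

Since $\epsilon\le\gamma^2/9$, Lemma 4 applies with $v=3\gamma^2/8$. Substituting $T=\Theta(\epsilon^{-1/2})$ and $P=\Theta(n^2/(T^5\log^3n))$ gives both bounds. ∎

**Corollary 1.** Fix $\sigma\in(0,1/2)$. Let $n$ be large, let $n^{-\sigma/4}\le\epsilon\le\log^{-2}n$, and let $n^{1+\sigma}\le M\le n^{2-\sigma}$. For $n\times n$ games whose entries have $O(\log n)$ bits, both of the following are $\Theta(\epsilon^{-1/2})$:

- the number of rounds needed to find an $\epsilon$-equilibrium with $M$ entry queries;
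- the number of passes needed to find an $\epsilon$-equilibrium with $M$ bits of memory.

*Proof.* Take $\theta=(\sigma\ln n)/24$ in Theorem 1 and use Remark 1. This gives $O(\epsilon^{-1/2}/\sigma)$ rounds with $O(n^{1+3\sigma/4}\log^2n)$ queries or bits. In the other direction, both bounds of Theorem 2 are $\Omega(n^{2-7\sigma/8}/\log^3n)$, which exceeds $M$. ∎

## 6 Sublinear memory

Theorem 1 stores several numbers for every strategy. We now consider tall games, where even one bit per row is too much. Upper bounds with exponent $2/3$ are familiar from ball acceleration [CJJ+20, CJJS24]. We include a short direct proof of one, together with a matching lower bound.

**Theorem 3.** Consider row streams of matrices in $[-1,1]^{m\times n}$.

1. The game can be weakly solved in $\widetilde O(\epsilon^{-2/3})$ passes, using $\mathrm{poly}(n,1/\epsilon,\log m)$ words.
2. There are constants $c,C,\epsilon_0>0$ such that the following holds for $\epsilon\le\epsilon_0$ and $m\ge n\ge C\epsilon^{-2}\log m$. Any algorithm that weakly solves the game in at most $c\,\epsilon^{-2/3}$ passes uses at least $c\,m\epsilon^2$ bits.

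*Proof of part 1.* Let $D=\lceil\log_2(em)\rceil$. For each $v$ in an $\epsilon/2$-spaced grid covering $[-1,1]$, run the following procedure for $T+D$ passes. All values of $v$ run in parallel.

In pass $t$, give row $i$ the weight $2^{c_i}$, where $c_i$ counts the earlier iterates $x_{t'}$ with $[Ax_{t'}]_i>v$. Sample $\widetilde O(n(T+D))$ rows independently in proportion to their weights, and store them. Let $x_t$ be the maximum-entropy point of $\Delta^n$ that satisfies $[Ax]_i\le v$ for all stored rows. Abort if there is no such point. A run with $v\ge\mathrm{val}(A)$ never aborts.

Halfspaces have VC dimension $O(n)$. So by the $\varepsilon$-net theorem [HW87], with high probability each $x_t$ violates at most a $1/(T+D)$ fraction of the current weight. The total weight then stays below $em$. Consequently, each row is violated by at most $D$ iterates.

The feasible sets are nested, and entropy is $1$-strongly concave in $\ell_1$. Hence

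$$\sum_t\|x_{t+1}-x_t\|_1^2\le2\ln n .$$

Put $\ell=\sqrt{4D\ln n/T}$. Call $t\le T$ *good* if the next $D$ steps all have length at most $\ell$. At most $2\ln n/\ell^2$ steps are longer than $\ell$, so at least $T/2$ indices are good.

Every row is satisfied by one of $x_t,\dots,x_{t+D}$. So a good iterate violates each row by at most $D\ell$. The average of the good iterates therefore violates each row by at most

$$2D^2\ell/T=\widetilde O(T^{-3/2}).$$

This is at most $\epsilon/2$ for a suitable $T=\widetilde O(\epsilon^{-2/3})$. Output this average for the smallest $v$ whose run did not abort. ∎

*Proof of part 2.* Let $T=\lfloor c_1\epsilon^{-2/3}\rfloor$ for a small constant $c_1$. Let $d=\lfloor n/2\rfloor$, let $P$ be the largest even integer at most $m/(T+1)$, and put $\gamma=1/\sqrt{2(T+1)}$.

Publicly draw independent uniform vectors $u_{t,p}\in\{\pm1\}^d$, for $0\le t\le T$ and $p\in[P]$. Consider the following affine functions on the unit $\ell_1$ ball of $\mathbb R^d$:

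$$\gamma-\langle u_{0,1},x\rangle;\qquad\langle u_{t-1,p}-u_{t,f_t(p)},x\rangle\quad(1\le t\le T,\ p\in[P]);\qquad\langle u_{T,p},x\rangle\quad(p\text{ odd}).$$

Their values at the $2d$ vertices of the ball, divided by two, form the rows of a game with entries in $[-1,1]$. Duplicate rows and columns to reach size $m\times n$.

If $p_T$ is odd, the $T+2$ functions along the pointer path sum to $\gamma$. Hence $\mathrm{val}(A)\ge\gamma/(2(T+2))$.

Suppose $p_T$ is even. Put $z=\sum_{t=0}^Tu_{t,p_t}$ and $\xi=1/(4(T+2))$. The quantity $\langle u_{t,p},z\rangle-d\,\mathbb 1[p=p_t]$ is a sum of at most $(T+1)d$ independent signs. We have $d\ge C'T^3\log m$, where $C'$ grows with $C$. By Hoeffding's inequality and a union bound, with probability at least $0.95$ all these quantities have magnitude at most $\xi d$.

On that event $\|z\|_2^2\le2(T+1)d$, so $x=\gamma z/d$ lies in the $\ell_1$ ball. Every function in the list is at most $2\gamma\xi$ at $x$. Hence $\mathrm{val}(A)\le\gamma/(4(T+2))$.

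The two cases differ by $\Theta(T^{-3/2})$, which exceeds $2\epsilon$ when $c_1$ is small. For large $C$ we also have $P\ge C_0T^2\log P$. Lemma 4 gives a memory bound of $\Omega(P/T^2)=\Omega(m\epsilon^2)$. ∎

## 7 Applications

### 7.1 Linear programming in few rounds

**Corollary 2.** Consider the program $\max\{c^\top x:Ax\le b,\ x\ge0\}$, with all entries of $A$, $b$ and $c$ in $[-1,1]$. Suppose it has optimal primal and dual solutions with $\|x^\star\|_1\le R$ and $\|y^\star\|_1\le R'$, for known $R,R'\ge1$. For $\epsilon\in(0,1]$, one can find $x\ge0$ with

$$Ax\le b+\epsilon\mathbf 1,\qquad c^\top x\ge\mathrm{OPT}-\epsilon$$

in $\widetilde O(\sqrt{RR'/\epsilon})$ expected rounds and $\widetilde O((m+n)(RR'/\epsilon)^2)$ expected time.

*Proof.* Restrict the Lagrangian $c^\top x-y^\top(Ax-b)$ to the simplices $\{x\ge0,\ \|x\|_1\le R\}$ and $\{y\ge0,\ \|y\|_1\le R'+1\}$. This is a matrix game with value $\mathrm{OPT}$ and entries bounded by $5RR'$. Once $b$ and $c$ have been read, each of its rows and columns is determined by at most one row or column of $A$. Apply Theorem 1 after rescaling.

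Let $x$ belong to the resulting $\epsilon$-equilibrium, and put $\nu=\|(Ax-b)_+\|_\infty$. Then $c^\top x-(R'+1)\nu\ge\mathrm{OPT}-\epsilon$. Dual feasibility of $y^\star$ gives $c^\top x\le\mathrm{OPT}+R'\nu$. Together these imply $\nu\le\epsilon$ and $c^\top x\ge\mathrm{OPT}-\epsilon$. ∎

### 7.2 Linear programming in low dimension

A game with $n$ columns is a linear program in $n+1$ variables. Take $\epsilon=\sqrt{C\log m/n}$ in Theorem 3(2).

**Corollary 3.** Let $m\ge n\ge C_1\log m$ for a large enough constant $C_1$. Consider a streaming algorithm that estimates, to within $n^{-1/2}$, the optimum of linear programs with $n+1$ variables, $m+O(n)$ constraints and coefficients in $[-1,1]$. If it uses $o(m/n)$ bits of memory, then it makes $\Omega((n/\log m)^{1/3})$ passes.

Thus no fixed polynomial amount of memory in the dimension permits a number of passes polylogarithmic in the dimension and the number of constraints.
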